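\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{comment}[thm]{Comment}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\map}{\dashrightarrow}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Abelian fiber spaces are bounded up to deformation}
\author{Claude}
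\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimal Abelian fiber spaces with canonical singularities, whose base, canonical class and fiber multiplicities are bounded, have finitely many deformation types. No bound on a polarization or on a multisection is assumed.
\end{abstract}

\maketitle

Relatively minimal, projective elliptic surfaces with given base genus, Euler characteristic and multiplicities usually do not form a bounded family. They still fall into finitely many deformation classes, since their Tate-Shafarevich twists move in finitely many connected analytic families \cite{Kod}. Koll\'ar \cite{Kol25} extended one part of this theory, the construction of a twist with a section, to Abelian fiber spaces. Here we extend the finiteness theorem, for fibers and bases of any dimension. We work over $\C$.

\begin{defn}[Minimal Abelian fiber spaces]
An {\it Abelian fiber space} is a morphism $\pi:X\to Z$ of normal varieties, with $\pi_*\OO_X=\OO_Z$ and $0<\dim Z<\dim X$, whose general fibers are Abelian torsors. Unless we say otherwise, $X$ and $Z$ are projective. We call $\pi$ {\it minimal} if $X$ is log terminal and $K_X\simq\pi^*N$ for a $\Q$-Cartier $\Q$-divisor $N$.

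The {\it multiplicity} over a prime divisor $D\subset Z$ is the gcd of the coefficients of $\pi^*D$, computed over the generic point of $D$.
\end{defn}

\begin{defn}[Deformations over the base]\label{def.defn}
A {\it deformation of $X$ over $Z$} is a proper morphism of complex spaces $X_S\to Z\times S$, where $S$ is a connected complex manifold and $X$ is one of the fibers $X_s$, such that
\begin{enumerate}
\item every point of every $X_s$ has a neighborhood in $X_S$ that is isomorphic, over $Z\times S$, to a product of open subsets of $X_s$ and of $S$, and
\item $X_S$ is homeomorphic to $X\times S$ over $Z\times S$.
\end{enumerate}
The other fibers need not be algebraic. Two Abelian fiber spaces are {\it equivalent} if a chain of such deformations joins them. They are then homeomorphic over $Z$, and diffeomorphic if one of them is smooth.
\end{defn}

\begin{assumption}\label{bdd.ass}
Let $\pi:X\to Z$ be a minimal Abelian fiber space and $k=\dim Z$. We say that $\pi$ is {\it $r$-bounded} if $\dim X\leq r$ and
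\begin{enumerate}
\item there is a very ample divisor $H$ on $Z$ with $H^k\leq r$ and $N\cdot H^{k-1}\leq r$,
\item the multiplicity over every prime divisor is at most $r$.
\end{enumerate}
\end{assumption}

A set of morphisms is {\it bounded} if its members occur among the fibers of finitely many projective families over varieties.

\begin{thm}[Finiteness]\label{main.thm}
For every $r$ there is a bounded set of Abelian fiber spaces such that every $r$-bounded Abelian fiber space with canonical singularities is equivalent to one of its members.

In particular, their total spaces form finitely many deformation classes and have finitely many homeomorphism types. The smooth ones have finitely many diffeomorphism types.
\end{thm}

If $K_X$ is semiample, with Iitaka fibration $\pi:X\to Z$, then $K_X\simq\pi^*N$ with $N$ ample. The number $N^{\dim Z}$ is the {\it Iitaka volume} of $X$.

\begin{cor}\label{iitaka.cor}
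Fix $n$ and $v$. Consider the projective $n$-folds with canonical singularities, semiample canonical class and Iitaka volume $v$, whose Iitaka fibration is an Abelian fiber space. They have finitely many deformation and homeomorphism types.

This applies to all good minimal models of Kodaira dimension $n-1>0$ and Iitaka volume $v$.
\end{cor}

\begin{cor}\label{h2.cor}
The $r$-bounded Abelian fiber spaces with canonical singularities and $H^2(X,\OO_X)=0$ form a bounded set.
\end{cor}

The main step is the following, which holds for log terminal singularities.

\begin{thm}[Bounded untwisting]\label{untwist.thm}
For every $r$ there is an $m$ such that every $r$-bounded Abelian fiber space is equivalent to an $r$-bounded one that has a rational multisection of degree $\leq m$, and whose generic fiber has a polarization of degree $\leq m$.
\end{thm}

\begin{say}[Plan of the proof]\label{plan}
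Let $V$ be the local system formed by the first homology of the smooth fibers. There are only finitely many possibilities for it (\ref{mono.cor}). Three things remain unbounded.

(\ref{plan}.1) {\it The polarization.} This happens when $V$ carries an invariant alternating form of type $(2,0)$. The key observation (\ref{key.lem}) is that the corresponding part of $V$ has no monodromy around any divisor of $X$. So it splits off as an Abelian scheme on a cover of $X$ that is \'etale in codimension 1. We then change the complex structure of that Abelian scheme.

(\ref{plan}.2) {\it The torsor.} Up to an element of bounded order, the class of the generic fiber comes from a \v{C}ech cocycle of local sections of $V_\Q$. These define vector fields that extend over all the singular fibers. Regluing by their flows removes the cocycle.

(\ref{plan}.3) {\it The minimal model.} At this point we have birational boundedness. A cone theorem, applied to a whole family at once, bounds the minimal models themselves.
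\end{say}

\begin{comment}
The bounds are not effective. We also do not decide whether the twists of bounded order left over in (\ref{plan}.2) can change the deformation type of a hyperk\"ahler manifold; see \cite[Conj.1]{Bai}.
\end{comment}

\begin{say}[Previous work]
The closest result is due to Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS}. They prove birational boundedness of irreducible Calabi-Yau varieties fibered in Abelian varieties, and finiteness of deformation classes of Lagrangian fibered primitive symplectic varieties. In both cases every invariant form has type $(1,1)$, and the continuous twists are either absent or provided by the symplectic form. Their Theorem~D allows any canonical class, but it is birational, and assumes both a rational section and the condition on invariant forms. Section~\ref{mono.sec} follows their use of Zarhin's trick and of period maps, which builds on \cite{Fal}. The choice of a polarization from the local system, when all invariant forms have type $(1,1)$, is also theirs.

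When a divisor of bounded degree on the fibers is given, boundedness theorems are proved in \cite{Bir, FHS, JJZ, Zhu}. Without such a divisor boundedness fails; see (\ref{k3.exmp}--\ref{pol.exmp}).

Analytic families of twists are studied in \cite{AR, BKV, CHL, Lin}, and the rational cohomology of twists in \cite{Bai}. Deformations of a family of tori with fixed monodromy appear in \cite{Fal, CHL}. Splitting a tangent bundle by a bivector and a closed 2-form is familiar from Poisson geometry \cite{DPPT}. Section~\ref{models.sec} adapts the methods of \cite{Kaw, FHS}; see also \cite{Li} and \cite{EFGMS}.
\end{say}

\section{Examples}

\begin{exmp}
Elliptic surfaces over $\PP^1$ with $\chi(\OO)=1$ and two fibers of multiplicity $e$ have $\deg N<1$ and fundamental group $\Z/e$. Thus (\ref{bdd.ass}.2) is needed.
\end{exmp}

\begin{exmp}\label{k3.exmp}
An elliptic K3 surface with a section has projective twists of every order $e$. A twist of order $e$ has no multisection of degree $<e$. These fiber spaces are 2-bounded, but do not form a bounded set.
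\end{exmp}

\begin{exmp}\label{pol.exmp}
Let $A_e$ be a very general Abelian surface of type $(1,e)$ and $C$ a fixed curve. Twisting $A_e\times C\to C$ does not change the fibers, so twists alone are not enough in Theorem~\ref{main.thm}.

Invariant forms of type $(2,0)$ do not always come from isotrivial factors. They also occur on the fiber square of the non-rigid family of \cite{Fal}.
\end{exmp}

\begin{exmp}
In \cite{Kol25} there is a smooth elliptic fibration over an Enriques surface whose total space has fundamental group $\Z^2$. Since $\Z^2\to\Z/2$ does not split, no equivalent fiber space has a rational section. So Theorem~\ref{untwist.thm} has to allow multisections, even if there are no multiple fibers.
\end{exmp}

\section{Vertical vector fields}

\begin{say}[Notation]\label{not.say}
Let $\pi:X\to Z$ be a minimal Abelian fiber space of relative dimension $d$, and $K=\C(Z)$. Let $j:U\hookrightarrow Z$ be a smooth, dense, Zariski open subset over which $X$ is a torsor under an Abelian scheme $A$. We shrink $U$ when convenient. Since $H^1(K,A)$ is torsion, there are $e>0$ and a finite \'etale morphism
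$$
\psi:X_U\to A\quad\text{such that}\quad \psi(x+a)=\psi(x)+ea.
$$
Thus $\psi^{-1}(0)$ is an $A[e]$-torsor contained in $X_U$.

Let $V$ be the local system $H_1(X_z,\Z)$ on $U$. Then $\Lie A_z=V_{\R,z}$, with a complex structure $J_z$, and flat sections of $V_\R$ are holomorphic sections of $\Lie A$.

An {\it invariant form} is a monodromy invariant alternating form on $V$. A {\it polarization} is an integral invariant form that has type $(1,1)$ and is positive; its {\it degree} is its determinant. It defines a Hodge norm $\|\cdot\|$ on $\wedge^p\Lie A$. Any two polarizations give uniformly comparable norms.

We use the following facts from \cite[4.1--2]{Del2}. The local system $V_\Q$ is semisimple, and its isotypic components are sub-variations of Hodge structure. The invariant forms make up a Hodge structure, which is the image of $H^2$ of any smooth projective model of $X$, or of $A$.
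\end{say}

\begin{lem}\label{ext.lem}
Let $Z_1\subset Z$ be a Euclidean open subset, and $w$ a holomorphic section of $\wedge^p\Lie A$ over $Z_1\cap U$. Assume that $\|w\|$ is bounded near every point of $Z_1$. Then the vertical $p$-vector field given by $w$ extends to the smooth locus of $\pi^{-1}(Z_1)$.
\end{lem}

Proof. We may assume that some multiple $aK_X$ has a generator $\Omega$ over $Z_1$. The measure $\mu=|\Omega|^{2/a}$ is a smooth, positive volume form on the smooth locus. It is finite on compact sets since $X$ is log terminal. Over $U$ it is translation invariant, because $\Omega$ is.

Let $\omega$ be a Fubini-Study form on $X$. The pointwise norm $|w|^2$ is a constant multiple of $\omega^p(w\wedge\bar w)$. On a smooth fiber, the average of $\omega^p$ over all translations is the $p$th power of the flat K\"ahler form in the class of $\omega$. So the average of $|w|^2$ is $\|w\|^2$. For compact $Z_2\subset Z_1$ this gives
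$$
\int_{\pi^{-1}(Z_2\cap U)}|w|^2\,d\mu=\int_{\pi^{-1}(Z_2\cap U)}\|w\|^2\,d\mu<\infty.
$$
On a manifold, square integrable holomorphic functions extend across nowhere dense analytic subsets. \qed

\medskip
For $p=1$ we get a derivation of $\OO_X$ by normality. It is tangent to the compact fibers, so its flow $\exp(tw)$ is an automorphism of $\pi^{-1}(Z_1)$ over $Z_1$ for every $t\in\C$. Any two of these flows commute, since they do over $U$.

\begin{cor}\label{flat.cor}
Every section of $j_*V_\R$ over $Z_1$ defines a vertical vector field on $\pi^{-1}(Z_1)$.
\end{cor}

Proof. On the complement of a normal crossing divisor, a single valued flat section of a polarized variation of Hodge structure has locally bounded Hodge norm \cite[5.21]{CKS}. Apply this on a log resolution of $(Z,Z\setminus U)$, and use (\ref{ext.lem}). \qed

\begin{lem}\label{20.lem}
Let $\tilde X\to X$ be a projective resolution. If a class $\xi\in H^2(\tilde X,\C)$ of type $(2,0)$ or $(0,2)$ vanishes on the general fibers of $\tilde\pi:\tilde X\to Z$, then it vanishes on all fibers.
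\end{lem}

Proof. By conjugation we may take $\xi$ of type $(0,2)$. Since $X$ is log terminal and $K_X\simq\pi^*N$, the sheaf $R^2\tilde\pi_*\OO_{\tilde X}=R^2\pi_*\OO_X$ is torsion free \cite[10.15]{Kol95}. So $\xi$ gives the zero section of it. Hence $\xi$ pulls back to 0 on a resolution of any component of any fiber. By \cite[8.2.7]{Del3}, this implies that $\xi$ vanishes on the fiber. \qed

\section{Changing the polarization}

\begin{say}[The unramified part]\label{V1.say}
For each prime divisor $E\subset X\setminus X_U$, take a small loop around its general point and project it to $U$. These loops generate a normal subgroup of $\pi_1(U)$. Let $V_1\subset V$ be the part fixed by this subgroup. Equivalently, $V_1$ is the largest local subsystem whose pull-back to $X_U$ extends to the smooth locus $X^{\rm sm}$.

Then $V_{1,\Q}$ is a sum of isotypic components. Let $V_{2,\Q}$ be the sum of the others, and $A_1,A_2\subset A$ the corresponding Abelian subschemes. The two summands are orthogonal for every invariant form.
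\end{say}

\begin{lem}\label{key.lem}
Every invariant form on $V_2$ has type $(1,1)$.
\end{lem}

Proof. Let $\sigma_0$ be an invariant form of type $(2,0)$ on $V_2$, extended by 0 on $V_1$. View it as a complex valued form on $V_\R$. Let $W\subset V_{2,\R}$ be the orthogonal complement of its kernel with respect to a polarization. We show that $W\subset V_{1,\R}$, which forces $\sigma_0=0$.

(\ref{key.lem}.1) {\it A bivector.} The local system $W$ is $J$-stable. The equation $\sigma_0(Jx,y)=i\sigma_0(x,y)$ determines $J$ on $W$, so $J|_W$ and the Hodge metric of $W$ are flat. Thus $W$ spans a holomorphic subbundle of $\Lie A$, hence a vertical foliation $\mathcal F$ on $X_U$. The inverse of $\sigma_0|_W$ is a holomorphic section $\beta$ of $\wedge^2\Lie A$ with constant norm. By (\ref{ext.lem}) it extends to $X^{\rm sm}$.

(\ref{key.lem}.2) {\it A 2-form.} Locally over $U$, use real coordinates $(x,z)\in (V_\R/V)\times U$ on $A$. Let $\sigma_A$ be the pull-back of $\sigma_0$ by $x$; it is a well defined 2-form on $A$.

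Let $\bar A$ be a smooth compactification of $A$. By (\ref{not.say}) there is a $\tau\in H^0(\bar A,\Omega^2)$ that restricts to $\sigma_0$ on the fibers. In our coordinates
$$
\tau=\sigma_A+b(x,z)\,dx\wedge dz+c(x,z)\,dz\wedge dz,
$$
with $b,c$ periodic in $x$. So $n^{-2}[n]^*\tau$ converges to $\sigma_A$ locally uniformly as $n\to\infty$. These forms lie in the finite dimensional space $H^0(\bar A,\Omega^2)$, hence so does $\sigma_A$. Therefore $\sigma:=\psi^*\sigma_A$ extends holomorphically to $X^{\rm sm}$.

(\ref{key.lem}.3) {\it A local product.} Let $u$ be the composite of $\psi$, of $x$, and of the orthogonal projection to $W$. It is a multivalued holomorphic submersion from $X_U$ to $W$. Continuation along a loop changes $u$ by an affine map, whose linear part is the monodromy of $W$. We have $\sigma=u^*\sigma_0$, and $du$ is an isomorphism on $\mathcal F$.

So a constant multiple of $\beta\circ\sigma:T_X\to T_X$ is, on $X_U$, the projection to $\mathcal F$ with kernel $\ker du$. It extends to an idempotent on $X^{\rm sm}$. Its image and kernel are complementary, nonsingular foliations. A general point of a divisor $E\subset X\setminus X_U$ thus has a neighborhood $P\times Q$, a product of polydiscs, with $\mathcal F$ tangent to $P$ and $\ker du$ tangent to $Q$.

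Since $\pi$ is constant along $P$, the intersection of $P\times Q$ with $X_U$ has the form $P\times Q^\circ$. On this set, a germ of $u$ depends only on the $P$ coordinate. It is therefore unchanged along loops in $Q^\circ$. So the monodromy of $W$ around $E$ is trivial. \qed

\begin{prop}\label{split.prop}
There are a Galois cover $Z'\to Z$ with group $G$, a projective Abelian scheme $B\to Z'$ extending the pull-back of $A_1$, a normal projective scheme $Y\to Z'$, and an integer $e>0$, with the following properties.
\begin{enumerate}
\item $G$ acts on $B$ and on $Y$, and $B[e]$ acts on $Y$ compatibly with $G$.
\item $X\cong\bigl((B\times_{Z'}Y)/B[e]\bigr)/G$ over $Z$, where $B[e]$ acts anti-diagonally.
\item $B\times_{Z'}Y\to X$ is \'etale in codimension 1.
\end{enumerate}
\end{prop}

Proof. Fix a polarization of $A_1$ and a prime $\ell\geq3$ not dividing its degree. Let $G$ be the monodromy group of $V_1/\ell$, and $Z'\to Z$, $X'\to X$ the corresponding normal covers. By the definition of $V_1$, the latter is \'etale over $X^{\rm sm}$. So $X'\to Z'$ is a minimal Abelian fiber space.

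The monodromy group of $V_1$ on $X'$ is torsion free. The smooth locus of a log terminal germ has finite fundamental group \cite{Bra}. Hence $V_1$ extends to a local system on all of $X'$. Near any point of $X'$, the period map of $A_1$ thus lifts, on the complement of an analytic subset, to the Siegel space. View that space as a bounded convex domain. The lift extends by normality, and stays in the domain by the maximum principle. We obtain a morphism from $X'$ to the fine moduli space with level $\ell$ structure. Its image $M$ is proper and contains no rational curves, since $\PP^1$ is simply connected.

This morphism factors through a rational map $Z'\map M$. By \cite[0.2]{Amb} there is a klt pair $(Z',\Delta')$. The fibers of a proper birational morphism onto a klt pair are rationally chain connected \cite[1.5]{HM}. Applying this to the graph, we see that $Z'\to M$ is a morphism. Let $B$ be the pull-back of the universal family. The $G$-action extends to $B$ since $Z'$ is normal.

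By (\ref{ext.lem}), local sections of $\Lie B$ give commuting flows on $X'$. Sections of $V_1$ act trivially, since they do on a dense subset. So $B$ acts on $X'$ over $Z'$.

Compose $\psi$ with a multiple of the projection $A\to A_1$. We get a $G$-equivariant map $q:X'\map B$ over $Z'$ such that $q(x+b)=q(x)+eb$ for some $e>0$. The fibers of $B$ contain no rational curves, so $q$ is a morphism, again by \cite{HM}. Set $Y=q^{-1}(0)$. The action map $B\times_{Z'}Y\to X'$ is the pull-back of $[e]:B\to B$ by $q$, hence a $B[e]$-torsor. In particular $Y$ is normal. \qed

\begin{defn}\label{adapted.defn}
Let $\lambda$ be a polarization. A divisor on $X$ is {\it adapted} to $\lambda$ if its class on the fibers is $a\lambda+\nu$ with $a\in\Q$, where $\nu$ is supported on a sum of isotypic components of $V_\Q$ on which all invariant forms have type $(1,1)$.
\end{defn}

\begin{prop}\label{pol.prop}
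Let $\Sigma$ be the space of nondegenerate real invariant forms. Let $\lambda$ be an integral form that lies in the same connected component of $\Sigma$ as a polarization $\omega$. Then $X$ is equivalent to a minimal Abelian fiber space with the same $V$, the same $N$ and the same multiplicities, for which $\lambda$ is a polarization, and which has an ample divisor adapted to $\lambda$.
\end{prop}

Proof. Write $\lambda=\lambda_1+\lambda_2$ and $\omega=\omega_1+\omega_2$ according to (\ref{V1.say}). By (\ref{key.lem}), a path from $\omega_2$ to $\lambda_2$ consists of nondegenerate forms of type $(1,1)$. So $\lambda_2$ is positive.

Let $\mathbf G$ be the centralizer of the monodromy in $\mathrm{GL}(V_{1,\Q})$. Its real orbits on nondegenerate invariant forms are open. Indeed, given such a form $\theta$, every invariant form is $\theta(a\cdot,\cdot)$ for a $\theta$-selfadjoint $a\in\Lie\mathbf G(\R)$, and this is the derivative of the orbit map in the direction $a/2$. Hence $\lambda_1(g_0\cdot,g_0\cdot)=\omega_1$ for some $g_0\in\mathbf G(\R)^\circ$. Then $\lambda_1$ polarizes the complex structures $g_0J_zg_0^{-1}$ on $V_1$.

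(\ref{pol.prop}.1) {\it The deformation.} Write $B=(V_1\otimes\OO_{Z'})/(F+V_1)$, where $F$ is the Hodge subbundle. Consider those $g\in\mathbf G(\C)$ for which $gF$ meets $V_{1,\R}$ only in 0, at every point of $Z'$. Since $Z'$ is compact, they form an open set, which contains $\mathbf G(\R)$. Let $S$ be its connected component containing $1$. For $g\in S$ set
$$
B_g=(V_1\otimes\OO_{Z'})/(gF+V_1),\qquad X_g=\bigl((B_g\times_{Z'}Y)/B[e]\bigr)/G.
$$
This makes sense since $g$ commutes with $G$ and $B_g[e]=\frac1eV_1/V_1=B[e]$. We get holomorphic families $B_S$ and $X_S$.

Each $B_g$ is equivariantly homeomorphic to $V_{1,\R}/V_1$, which gives (\ref{def.defn}.2). For (\ref{def.defn}.1), note that $X_S$ is locally the quotient of $B_S\times_{Z'}Y$ by the finite stabilizer of a point. The projection to $Y\times S$ is smooth and equivariant. By averaging, we can choose coordinates along its fibers on which the stabilizer acts by a fixed linear representation. In these coordinates the quotient is a product with $S$.

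(\ref{pol.prop}.2) {\it The fiber over $g=g_0$.} The general fibers of $X_g\to Z$ are torsors under $V_\R/V$, with complex structure $gJg^{-1}$ on $V_1$ and $J$ on $V_2$. They are polarized by $\lambda$.

The class $2\lambda_1$ is represented by a relatively ample line bundle on $B_g$. Tensor it with a sufficiently ample line bundle from $Y$, and take the norm to $X_g$. The result is ample, so $X_g$ is projective. Its class on $V_1$ is a multiple of $\lambda_1$, so it is adapted to $\lambda$ by (\ref{key.lem}).

Finally, $B_g\times_{Z'}Y$ is smooth over $Y$, and \'etale in codimension 1 over $X_g$. So $X_g$ is log terminal, with the same multiplicities as $X$. The canonical class of $B_g\times_{Z'}Y$ is the pull-back of $K_Y-c_1(\Lie B_g)$, and $g$ gives an isomorphism $\Lie B\cong\Lie B_g$. Restricting to the zero section of $B\times_{Z'}Y$ shows that $K_Y-c_1(\Lie B)$ is $\Q$-linearly equivalent to the pull-back of $N$. Hence the same holds for $K_{X_g}$. \qed

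\section{Twisting}

A class $\gamma\in H^1(U,V_\Q)$ is {\it parabolic} if it vanishes on a small loop around each divisorial component of $Z\setminus U$. Since $V_\Q/V$ is the torsion subgroup of $A$, every $\gamma$ has an image $[\gamma]\in H^1(K,A)$.

\begin{lem}\label{cech.lem}
If $\gamma$ is parabolic, then $[\gamma]=[\gamma_0]$ for some $\gamma_0\in H^1(Z,j_*V_\Q)$.
\end{lem}

Proof. Let $\tilde X\to X$ be a projective resolution that is an isomorphism over $U$. Use a polarization to identify $V_\Q$ with $R^1\tilde\pi_*\Q|_U$. Let $P\subset H^2(\tilde X,\Q)$ consist of the classes that vanish on the general fibers, and $P_0\subset P$ of those that vanish on all fibers. The Leray spectral sequence over $U$ gives a map $\rho:P\to H^1(U,V_\Q)$.

The parabolic classes form the intersection cohomology group $IH^1(Z,V_\Q)$, since Deligne's truncations along strata of codimension $\geq2$ do not affect degrees $\leq1$. By the decomposition theorem \cite{BBD}, the intersection complex of $V_\Q$, placed in degrees $\geq 1$, is a direct summand of $R\tilde\pi_*\Q$. So $\gamma\in\rho(P)$.

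By (\ref{20.lem}), the Hodge structure $P/P_0$ has type $(1,1)$. Thus $P_0$ has a complement in $P$ spanned by Chern classes of line bundles. Such a line bundle defines a section of the dual Abelian scheme, and $\rho$ maps its Chern class to the Kummer class of that section, up to sign. Rational multiples of Kummer classes map to 0 in $H^1(K,A)$. On the other hand, $\rho|_{P_0}$ factors through $H^1(Z,R^1\tilde\pi_*\Q)$, hence through $H^1(Z,j_*V_\Q)$. \qed

\begin{prop}\label{twist.prop}
Let $\gamma$ be parabolic. Then $X$ is equivalent to a minimal Abelian fiber space $X'\to Z$ such that
\begin{enumerate}
\item $X'$ is isomorphic to $X$ locally over $Z$, and has the same $A$ and $N$,
\item $[X'_K]=[X_K]-[\gamma]$ in $H^1(K,A)$, and
\item for any given ample divisor on $X$, there is an ample divisor on $X'$ with proportional class on the fibers.
\end{enumerate}
\end{prop}

Proof. By (\ref{cech.lem}) we may represent $\gamma$ by a cocycle $\gamma_{ik}\in H^0(Z_i\cap Z_k,j_*V_\Q)$ on a finite Euclidean open cover of $Z$. After shrinking the $Z_i$, there is an $e$ such that all the $e\gamma_{ik}$ are integral. We also require that $X_U$ contain an $A[e]$-torsor $M$.

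By (\ref{flat.cor}) the $\gamma_{ik}$ are commuting vertical vector fields. For $t\in\C$, glue the $\pi^{-1}(Z_i)$ by $\exp(t\gamma_{ik})$. This gives a family $X_t$ satisfying (\ref{def.defn}.1). If $\{\rho_k\}$ is a partition of unity, then the homeomorphisms $\exp(t\sum_k\rho_k\gamma_{ik})$ of $\pi^{-1}(Z_i)$ trivialize the cocycle. So (\ref{def.defn}.2) holds.

For $t=\pm1$, the gluing maps are translations by $e$-torsion points over $U$. So the copies of $M$ glue to an $A[e]$-torsor $M'$. Let $X'=X_{\pm1}$, with the sign chosen so that $M'$ has class $[M]-\gamma$ in $H^1(U,V_\Q/V)$.

Next we show that $X'$ is projective. Let $D$ be an ample Cartier divisor on $X$. By the theorem of the square,
$$
\textstyle\sum_{a\in A[e]}t_a^*D_K\sim e^{2d}D_K,
$$
where $t_a$ denotes translation. So there is a Cartier divisor $D'\sim e^{2d}D$ on $X$ whose horizontal part is $A[e]$-invariant. Every vertical prime divisor is a component of the preimage of a closed subset of $Z$, hence is preserved by vertical flows. Thus the gluing maps preserve $D'$, and it defines a relatively ample Cartier divisor on $X'$. This proves projectivity and (3).

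The closures of $M'$ and of the graph of the $A$-action are analytic, since this can be checked locally over $Z$. So they are algebraic, which gives (2). An isomorphism $\OO_X(aK_X)\cong\pi^*\OO_Z(aN)$ is translation invariant, hence it glues as well. This completes (1). \qed

\section{Bounds on the monodromy}\label{mono.sec}

In this section $\pi$ is $r$-bounded, and all bounds depend only on $r$ and on other explicitly fixed numbers.

\begin{say}[Height and bad divisors]
Let $C\subset Z$ be a general complete intersection of $k-1$ members of $|H|$. The {\it height} of an Abelian variety over $K$ is the degree of its Hodge bundle on a cover $C'\to C$ with semistable reduction, divided by $\deg(C'/C)$.

A prime divisor $D\subset Z$ is {\it good} if $A$ has good reduction at $D$, and $X_K$ has a point over the strict Henselization at $D$. The group of points of $A$ over that field is then divisible, so every $A[e]$-torsor contained in $X_K$ is unramified at $D$. Let $\Delta$ be the union of the other prime divisors, and $Z^\circ=Z^{\rm sm}\setminus\Delta$. Both $V$ and these torsors extend to $Z^\circ$, since subsets of codimension $\geq2$ do not affect its fundamental group.
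\end{say}

\begin{lem}\label{deg.lem}
The height of $A$ and the degree $\Delta\cdot C$ are bounded. In particular, the pairs $(Z,Z^\circ)$ form a bounded set.
\end{lem}

Proof. The canonical bundle formula \cite{Kol07} gives $N\simq K_Z+B_Z+M_Z$. Here $M_Z\cdot C\geq0$ is the height of $A$. The coefficient of $D$ in $B_Z\geq0$ is $1-c_D$, where $c_D$ is the log canonical threshold of $\pi^*D$ over the generic point of $D$. By adjunction $K_Z\cdot C\geq-2-(k-1)r$, so the height and $B_Z\cdot C$ are bounded. Log canonical thresholds satisfy the ascending chain condition \cite{HMX}, so the nonzero coefficients of $B_Z$ are bounded away from 0. Thus its support has bounded degree.

By \cite{Zar}, $(A\times A^\vee)^4$ has a principal polarization. Its level 3 cover $C'\to C$ has bounded degree, and maps with bounded degree to a fixed Satake compactification. So $C'$ meets the boundary in a bounded number of points. This bounds the number of points of $C$ where $A$ does not have potentially good reduction.

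It remains to show that $D$ is good if $c_D=1$ and $A$ has potentially good reduction. The fiber over the generic point of $D$ is then generically reduced, so there is a point over the strict Henselization. To check good reduction, replace $Z$ by the Henselization of $C$ at a point $p\in C\cap D$.

Make a cyclic base change after which $A$ extends to an Abelian scheme $A'$. The pull-back $X'$ of $X$ is normal, $X'_p=X_p$, and $(X',X'_p)$ is log canonical \cite[5.20]{KM}. A section identifies the generic fibers of $X'$ and $A'$. The log canonical classes of $(X',X'_p)$ and $(A',A'_p)$ are trivial over the base, so their pull-backs to a common resolution differ by a multiple of the fiber. This multiple is 0, since both pairs are log canonical and have a place of log discrepancy 0. The only such place of the second pair is $A'_p$. Hence $X'_p$ is birational to $A'_p$. The Galois group acts trivially on the former, hence on the latter. So it acts trivially on the torsion points, and $A$ has good reduction. \qed

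\begin{lem}\label{family.lem}
Fix $m$, and let $(Z,Z^\circ)$ be as above. Consider Abelian varieties $P$ over $K$, with a polarization and a $P[m]$-torsor. Assume that $P$ and the torsor are unramified on $Z^\circ$, and that the dimension, the height and the degree of the polarization are at most $m$.

Then there are finitely many families $\mathcal P\to\mathcal U\subset\cZ^\circ\subset\cZ\to T$ of polarized Abelian schemes with a $\mathcal P[m]$-torsor, such that each of these objects is obtained at the generic point of some fiber $(\cZ_t,\cZ_t^\circ)=(Z,Z^\circ)$.
\end{lem}

Proof. Fix a prime $\ell>m+2$. Let $Z'\to Z$ be the Galois cover that splits $P[\ell m]$ and the torsor. It has bounded degree and is \'etale over $Z^\circ$. So these covers, with their Galois actions, are bounded.

The level $\ell$ structure gives an equivariant rational map from $Z'$ to one of finitely many fine moduli spaces. Embed these by modular forms of a fixed weight $w$. The pull-back of a hyperplane has degree at most $wm\deg(Z'/Z)$ on the preimage of $C$. Hence the coordinates of the map are rational functions whose divisors of zeros and poles have bounded degree, and the maps are bounded. Now pull back the universal family and descend it by the Galois action. The torsor is given by one of finitely many cocycles of the Galois group. \qed

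\begin{cor}\label{mono.cor}
Let $\Gamma=\pi_1(Z^\circ)$, and let $\mu_1,\dots,\mu_s$ be the conjugacy classes of the loops around the components of $\Delta$. Up to isomorphism, there are finitely many possibilities for $(\Gamma,\mu_1,\dots,\mu_s,V)$.
\end{cor}

Proof. Apply (\ref{family.lem}) to $(A\times A^\vee)^4$. Algebraic families are topologically locally trivial over the strata of a finite stratification \cite{Ver}. So there are finitely many possibilities for $(\Gamma,\mu_1,\dots,\mu_s,V_\Q^{\oplus8})$. Since $V_\Q$ is semisimple, it is determined by $V_\Q^{\oplus8}$. By the Jordan-Zassenhaus theorem it contains finitely many $\Gamma$-lattices up to isomorphism. \qed

\begin{lem}\label{order.lem}
There are a bounded integer $m$ and a parabolic class $\gamma$ such that $[X_K]-[\gamma]$ comes from $H^1(Z^\circ,\frac1mV/V)$.
\end{lem}

Proof. The torsor $\psi^{-1}(0)$ gives a class $c\in H^1(\Gamma,V_\Q/V)$ that maps to $[X_K]$.

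Let $F\cong\C((t))$ be the completed local field of $C$ at a point of $\Delta$. A component of the fiber with coefficient $a$ gives a point of $X_F$ of degree $a$. By (\ref{bdd.ass}.2), $[X_F]$ is therefore killed by $r!$. The identity component of the N\'eron model gives a divisible subgroup of finite index in $A(F)$. So $A(F)\otimes\Q/\Z=0$, and $H^1(F,V_\Q/V)\to H^1(F,A)$ is injective. Thus $r!\,c$ vanishes on every $\mu_i$.

Choose a presentation of $\Gamma$ with $a$ generators and relators $w_1,\dots,w_b$, and words representing the $\mu_i$. An element $x\in V^a$ defines a crossed homomorphism on the free group. Set
$$
\partial:V^a\oplus V^s\to V^b\oplus V^s,\qquad
(x,y)\mapsto\bigl(x(w_l),\ x(\mu_i)-(\mu_i-1)y_i\bigr).
$$
For any Abelian group $R$, the kernel of $\partial\otimes R$ maps onto the classes in $H^1(\Gamma,V\otimes R)$ that vanish on all the $\mu_i$. The cokernel of
$$
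\ker(\partial\otimes\Q)\to\ker(\partial\otimes\Q/\Z)
$$
is the torsion subgroup of $\operatorname{coker}\partial$. By (\ref{mono.cor}) we can make the choices so that its order $m_1$ is bounded.

Set $m=m_1r!$. Then $mc$ is the image of $m\gamma$ for a parabolic class $\gamma\in H^1(\Gamma,V_\Q)$. So $c-\gamma$ is killed by $m$, hence it comes from $H^1(\Gamma,\frac1mV/V)$. \qed

\section{Minimal models in families}\label{models.sec}

The {\it ample model} of a $\Q$-divisor is the relative Proj of its section ring. In the next lemma, it exists for relatively big divisors by \cite{BCHM}. It is a birational contraction, and depends only on the relative numerical class.

\begin{lem}\label{cone.lem}
Let $\cX\to\cZ$ be a projective Abelian fiber space over a quasi-projective base. Assume that $\cX$ is $\Q$-factorial and terminal, and $K_\cX\simq0$ over $\cZ$. Then there are a finitely generated group $G$ of birational self-maps of $\cX$ over $\cZ$, and finitely many birational contractions $\phi_i:\cX\map\cW_i$ over $\cZ$, with the following property.

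If a $\Q$-divisor $L$ is ample on the generic fiber, then, for some $g\in G$, the ample model of $g^*L$ is one of the $\phi_i$.
\end{lem}

Proof. Let $K$ and $A$ now refer to $\cX\to\cZ$. Birational self-maps over $\cZ$ are isomorphisms in codimension 1, so they act on $N^1(\cX/\cZ)$.

(\ref{cone.lem}.1) {\it Reduction to a polyhedral cone.} An automorphism $1+eu$ of $A_K$ lifts to the automorphism $x\mapsto x+u\psi(x)$ of $\cX_K$. The elements of this form make up a finite index subgroup of the arithmetic group $\Aut(A_K)$. By reduction theory, the translates of one rational polyhedral cone of nef classes under this subgroup cover the ample cone \cite{PS}. (That proof only uses the endomorphism algebra with its Rosati involution, so it applies over $K$.) A rational nef class on $A_K$ is pulled back from an ample class on a quotient. So the cone is spanned by divisors $D_1,\dots,D_n$ on $\cX$ that are base point free on $\cX_K$.

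By the Lang-N\'eron theorem, $A(K)$ is finitely generated modulo a divisible subgroup. The latter acts trivially on $N^1(\cX/\cZ)$, since it preserves a lattice. Choose a free subgroup $\Lambda\subset A(K)$ that maps isomorphically to a subgroup of finite index in the quotient. Let $a_1,\dots,a_l$ be the vertices of a fundamental parallelepiped of $\Lambda$. Let $G$ be generated by $\Lambda$, and by lifts of finitely many generators of the above subgroup of $\Aut(A_K)$.

After applying an element of $G$, we have $L\equiv D:=\sum x_iD_i$ on $\cX_K$, with $x_i\geq0$. Since $D$ is ample there, $a\mapsto t_a^*D-D$ is an isogeny up to a rational factor. So $L-D$ is the image of some $a\in A(K)\otimes\Q$. After translating $L$ by $\Lambda$ and by the divisible subgroup, we may assume that $a=\sum y_ka_k$ is a convex combination. Then
$$
\textstyle L\simq\sum_{i,k}x_iy_k\,t_{a_k}^*D_i+(\text{vertical divisor}).
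$$
The negative of an effective vertical divisor is linearly equivalent over $\cZ$ to an effective one. So the vertical classes form a cone spanned by finitely many effective divisors.

Thus there are Cartier divisors $E_1,\dots,E_s$, base point free on $\cX_K$, such that for every $L$ some $g^*L$ is numerically equivalent over $\cZ$ to a nonnegative rational combination of the $E_i$.

(\ref{cone.lem}.2) {\it Finite generation.} Let $P=\PP_\cX(\oplus_i\OO(E_i))$, with coordinate hyperplanes $T_i$. Then $(P,\sum T_i)$ is log canonical, its log canonical class is $\Q$-trivial over $\cZ$, and its log canonical centers are the intersections of the $T_i$. These dominate $\cZ$. Choose an effective divisor $\Theta$, linearly equivalent to $\OO_P(1)$ over $\cZ$, that contains none of them. For small rational $\epsilon>0$, the pair $(P,\sum T_i+\epsilon\Theta)$ is log canonical with the same centers. Its log canonical class is semiample over a dense open subset of $\cZ$.

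By \cite[1.1]{HX}, a log canonical pair has a good minimal model over the base, provided it has one over an open subset that meets the image of every log canonical center. Hence the section ring of $\OO_P(1)$ is finitely generated over $\cZ$. This is the multigraded section ring of $E_1,\dots,E_s$. By variation of GIT quotients, only finitely many rational maps arise from its rays. \qed

\begin{prop}\label{bireg.prop}
Let $\mathcal Y\to\cZ\to T$ be projective morphisms, with $T$ a variety. Assume that $\mathcal Y$ is a torsor under an Abelian scheme with polarization $\lambda$, over an open subset of $\cZ$ that is dense in every fiber. Consider the minimal Abelian fiber spaces $X\to\cZ_t$ that have canonical singularities, are birational to $\mathcal Y_t$ over $\cZ_t$, and have an ample divisor $L$ adapted to $\lambda$. They form a bounded set.
\end{prop}

Proof. By Noetherian induction we may shrink $T$, and pass to finite \'etale covers, finitely many times. We may also assume that $T$ is smooth and irreducible, that the relevant points $t$ are dense in it, and that $\cZ$ and its fibers are normal.

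(\ref{bireg.prop}.1) {\it A minimal model of the family.} By \cite[1.1]{HX}, a resolution of the main component of $\mathcal Y$ has a good minimal model $\cX$ over $\cZ$. After shrinking $T$, each $\cX_t$ is terminal and birational to $\mathcal Y_t$, and $K_{\cX_t}$ is nef over $\cZ_t$. For $X$ as in the statement, $\phi:\cX_t\map X$ is then a crepant birational contraction. So $K_{\cX_t}$ is numerically trivial over $\cZ_t$, and the relative canonical model of $\cX$ is finite over $\cZ_t$. After shrinking $T$, this model equals $\cZ$. Thus $K_\cX\simq0$ over $\cZ$.

(\ref{bireg.prop}.2) {\it Extending $L$.} Choose a resolution $\tilde\cX\to\cX$. We may assume that it is smooth over $T$, and an isomorphism over the codimension 1 points of every $\cX_t$. Let $\mathbb H$ be the variation of Hodge structure $H^2(\tilde\cX_t,\Q)$. Let $\mathbb I$ be its quotient given by the invariant forms, and $\mathbb H_0\subset\mathbb H$ the classes that vanish on all fibers of $\tilde\cX_t\to\cZ_t$. By constructibility, these are variations of Hodge structure after shrinking $T$.

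Let $\mathbb I'\subset\mathbb I$ be the largest local subsystem of type $(1,1)$, and $\mathbb H'\subset\mathbb H$ its preimage. By (\ref{20.lem}), $\mathbb H'/\mathbb H_0$ has type $(1,1)$. So $\mathbb H'=\mathbb H_0\oplus\mathbb H_1$, where $\mathbb H_1$ has type $(1,1)$, hence finite monodromy. After a finite \'etale base change $\mathbb H_1$ is constant. It is then spanned by divisors on $\tilde\cX$, by \cite[4.1]{Del2} and the Lefschetz $(1,1)$-theorem.

The class $a\lambda+\nu$ of $L$ on the fibers lies in $\mathbb I'_t$. This is clear for $\lambda$. As for $\nu$, transport the sum of isotypic components in (\ref{adapted.defn}) along any path in $T$. It remains a sum of isotypic components. The invariant forms supported on it thus give a flat family of Hodge substructures of $\mathbb I$. Their Hodge numbers are constant, so they keep type $(1,1)$.

Let $\tilde L$ be the divisor on $\tilde\cX_t$ obtained from $L$ by pull-back and push-forward through a common resolution. Its class lies in $\mathbb H'_t$. So there is a $\Q$-divisor $\tilde\cL$ on $\tilde\cX$ such that $\tilde\cL_t-\tilde L$ is numerically trivial over $\cZ_t$. Since $X$ is log terminal, this difference descends from the common resolution to a $\Q$-Cartier divisor $Q$ on $X$. Then $L+Q$ is relatively ample. If $\cL$ is the push-forward of $\tilde\cL$ to $\cX$, then $\cL_t\simq\phi^*(L+Q)$. So $X$ is the ample model of $\cL_t$.

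(\ref{bireg.prop}.3) {\it Conclusion.} Replace $\cX$ by a small $\Q$-factorialization, and shrink $T$ so that it is small on every fiber. Now apply (\ref{cone.lem}), and choose common resolutions $p_i,q_i$ of $\cX$ and $\cW_i$. Shrink $T$ so that the following hold on every fiber.
\begin{itemize}
\item The generators of $G$ and their inverses are local isomorphisms at all codimension 1 points of $\cX_t$. The same then holds for every $g\in G$.
\item $\cW_{i,t}$ is normal, $p_i$ and $q_i$ restrict to resolutions, and the $q_i$-exceptional divisors restrict to exceptional divisors.
\end{itemize}
Given $X$, choose $\cL$ as in (\ref{bireg.prop}.2). For some $g$ and $i$ we have
$$
p_i^*g^*\cL=q_i^*(\text{relatively ample})+(\text{effective, $q_i$-exceptional}).
$$
Restricting to the fiber over $t$ shows that $\cW_{i,t}$ is the ample model of $g_t^*\cL_t$. Hence $X\cong\cW_{i,t}$ over $\cZ_t$. \qed

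\section{Main theorem}

\begin{say}[Proof of Theorem~\ref{untwist.thm}]\label{pf.say}
For each of the finitely many representations $V$ in (\ref{mono.cor}), the nondegenerate real invariant forms make up an open, semialgebraic cone in a vector space defined over $\Q$. It has finitely many connected components. Choose an integral point in each.

Let $X$ be $r$-bounded. By (\ref{pol.prop}), it is equivalent to an $r$-bounded $X_1$ for which one of the chosen forms $\lambda$ is a polarization, and which has an ample divisor adapted to $\lambda$.

Apply (\ref{order.lem}) to $X_1$, and then (\ref{twist.prop}) to the resulting class $\gamma$. We get an equivalent, $r$-bounded $X_2$. It has the same polarized Abelian scheme $(A,\lambda)$ as $X_1$, and an ample divisor adapted to $\lambda$. Its generic fiber is induced from an $A[m]$-torsor that is unramified on $Z^\circ$, with $m$ bounded. This torsor gives a rational multisection of degree $m^{2d}$. \qed
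\end{say}

\begin{say}[Proof of Theorem~\ref{main.thm}]\label{pf2.say}
If $X$ has canonical singularities, then so does the $X_2$ constructed in (\ref{pf.say}), by (\ref{def.defn}.1). By (\ref{deg.lem}) and (\ref{family.lem}), the generic fibers of the $X_2$, with their polarizations, come from finitely many families of torsors. Compactify these to families $\mathcal Y\to\cZ\to T$. By (\ref{bireg.prop}) the $X_2\to Z$ form a bounded set.

A bounded set of varieties has finitely many homeomorphism types \cite{Ver}, and its smooth members have finitely many diffeomorphism types. \qed
\end{say}

\begin{say}[Proof of Corollary~\ref{h2.cor}]
If $H^2(X,\OO_X)=0$, then $H^2(\tilde X,\Q)$ is spanned by divisors. So all invariant forms have type $(1,1)$. As at the beginning of the proof of (\ref{pol.prop}), the form $\lambda$ chosen in (\ref{pf.say}) is already a polarization, and every divisor is adapted to it. The proof of (\ref{cech.lem}) shows that $[\gamma]=0$ for every parabolic $\gamma$. Thus we can take $X_2=X$ in (\ref{pf2.say}). \qed
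\end{say}

\begin{say}[Proof of Corollary~\ref{iitaka.cor}]
The canonical bundle formula gives a generalized klt pair $(Z,B_Z+M_Z)$ whose log canonical class is ample of volume $v$. By \cite{HMX}, the coefficients of $B_Z$ lie in a fixed set satisfying the descending chain condition. The fibers have trivial canonical bundle and bounded Betti numbers, so a bounded multiple of the moduli part is Cartier on a high birational model \cite[3.1]{FM}.

For such pairs, \cite[Thms.1.3--4]{Bir} give a very ample $H$ with $H^k$ and $N\cdot H^{k-1}$ bounded, and show that the coefficients of $B_Z$ lie in a finite subset of $[0,1)$. If the multiplicity over $D$ is $a$, then the coefficient of $D$ is at least $1-\frac1a$. So $\pi$ is $r$-bounded for some $r=r(n,v)$, and Theorem~\ref{main.thm} applies.

If $\kappa(X)=n-1$, then the general fibers are curves of genus 1, so the Iitaka fibration is an Abelian fiber space. \qed
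\end{say}

\end{document}
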